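# Universality of the dilute Bose gas up to order ρ³, and the Lieb–Yngvason conjecture below the binding threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state energy density of a three-dimensional Bose gas differs by $O(\rho^3)$ from that of hard spheres with the same scattering length. This holds for all nonnegative radial potentials of finite range. It also holds for potentials with a repulsive core and an attractive part, such as Lennard–Jones potentials, at every coupling below the threshold for many-body binding. In this whole range we obtain a conjecture of Lieb and Yngvason, the Lee–Huang–Yang formula, and Wu's third-order upper bound. The last is new also for hard spheres.

## 1. Introduction

A *potential* is a radial measurable function $v:\mathbb R^3\to(-\infty,\infty]$ that is bounded below. Write $v_\pm=\max(\pm v,0)$, $x_{ij}=x_i-x_j$, and
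$$H_N(v)=T+V[v],\qquad T=-\sum_{i=1}^N\Delta_i,\qquad V[v]=\sum_{i<j}v(x_{ij}).$$
Hamiltonians are defined as quadratic forms on $H^1$ functions of finite potential energy. Their lowest energy is the same with or without Bose symmetry, and we use this freely. The scattering length $a=a(v)$ is given by
$$8\pi a=\inf\Big\{\int 2|\nabla\varphi|^2+v|\varphi|^2:\ \varphi-1\in\dot H^1(\mathbb R^3)\Big\}.$$
Let $e_v(\rho)$ be the ground state energy per unit volume at density $\rho$, in the thermodynamic limit of Dirichlet cubes. For hard spheres of scattering length $a$ we write $e^{\rm hs}_a$.

Lee, Huang and Yang [LHY], Wu [Wu], and Hugenholtz and Pines [HP] predicted that
$$\frac{e_v(\rho)}{4\pi a\rho^2}=1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho a^3\log(\rho a^3)+O(\rho a^3).\tag{1.1}$$
In particular $e_v$ should be *universal*: up to $O(\rho^3)$, it should depend on $v$ only through $a$. The $\rho^3$ term itself is expected to depend on the shape of $v$ [BHH, T1].

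### Previous results

For $v\ge0$, the leading term is due to Dyson [D] and to Lieb and Yngvason [LY1, LY2]. Fournais and Solovej proved the second-order lower bound, including hard spheres [FS1, FS2]. The matching upper bound was proved in [YY, BCS] for soft potentials, and in [B1, B2] for hard spheres and general repulsive potentials of finite range. The error in [B1, B2] is $O(\rho^{5/2+\delta})$ with a small $\delta>0$.

Brooks, Oldenburg, Saint Aubin and Schlein [BOSS] proved (1.1) as an upper bound for stable, compactly supported radial $v\in L^2$ without two-body bound states. The matching lower bound is open. Universality was therefore known only slightly beyond order $\rho^{5/2}$.

Much less is known when $v$ has an attractive part. A potential with $a>0$ can have many-body bound states [Ba], and then even the leading term is wrong. Lieb and Yngvason [LY2] conjectured that the leading term is correct if $a>0$ and $v$ has no $N$-body bound states for any $N$. Lee [L] and Yin [Y] proved the leading term when the negative part is sufficiently shallow or narrow. Reichmann and Triay [RT] describe sign-changing potentials as a major open problem.

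### New results

Call $v$ **subcritical** if there is $\delta>0$ such that
$$H_N(v-\delta v_-)\ge0\quad\text{on }L^2(\mathbb R^{3N})\text{ for all }N.$$
Say that $v$ has a **repulsive core** if one of the following holds.

- **(C1)** $v$ is bounded, and $v\ge c>0$ near the origin.
- **(C2)** For some $r_c>0$, $v=\infty$ on $|x|<r_c$ and $v$ is bounded on $|x|\ge r_c$.
- **(C3)** $v$ is bounded outside each neighbourhood of the origin, and $|x|^3v(x)\to\infty$ as $x\to0$.

**Theorem 1 (universality).** *Let $a=a(v)>0$, and assume one of the following:*

- **(A)** *$v$ is nonnegative and has finite range.*
- **(B)** *$v$ is subcritical, has a repulsive core, and is $O(|x|^{-\alpha})$ at infinity for some $\alpha>5$.*

*Then there are $C,\rho_0>0$, depending on $v$, such that*
$$|e_v(\rho)-e_a^{\rm hs}(\rho)|\le C\rho^3\qquad(0<\rho\le\rho_0).$$

**Corollary 2.** *Under the same assumptions, as $\rho\to0$,*
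$$e_v(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o\big(\sqrt{\rho a^3}\big)\Big),$$
*and (1.1) holds as an upper bound.*

Indeed, [FS2] gives the displayed formula as a lower bound for hard spheres, and [BOSS, Theorem 1] gives (1.1) as an upper bound for a square barrier of scattering length $a$. Theorem 1 transfers both bounds to $v$. It also reduces the missing lower bound in (1.1) to any single potential of type (A) or (B).

**Theorem 3 (Lieb–Yngvason conjecture below the threshold).** *Let $v$ be subcritical, with a repulsive core and $a>0$. If $v=O(|x|^{-\beta})$ at infinity for some $\beta>3$, then $e_v(\rho)/(4\pi a\rho^2)\to1$ as $\rho\to0$.*

Subcriticality is not a smallness assumption. For the family $v_+-\lambda v_-$, the couplings $\lambda\geq0$ at which all $H_N$ are nonnegative form an interval $[0,\lambda_c]$. Under the core and decay assumptions, $\lambda_c>0$ by (2.7) below. Our theorems cover every $\lambda<\lambda_c$. For $\lambda>\lambda_c$ their conclusions are false, because a gas of bound clusters gives $e(\rho)\le-c\rho$.

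We do not treat the single value $\lambda=\lambda_c$, and we do not prove the lower bound in (1.1).

### Method

We deform the potential at fixed scattering length and estimate the change in energy, using the exact ground state at a small chemical potential $\mu$.

Sections 3 and 4 show that its $k$-particle densities are $O(\mu^k)$ pointwise. Section 5 shows that its pair density is proportional to the square of the scattering solution, up to $O(\mu^3)$ in a suitable sense. A deformation that preserves $a$ does not see this main term, so the energy density changes by $O(\mu^3)$ (Section 6). Section 7 constructs the deformations. Condensation is never used.

The description of the pair density is a rigorous form of Tan's idea of the contact [T2]. We also use IMS localization, Herbst's argument for exponential moments, the differential inequality of [HH] for square roots of densities, and Dyson's Voronoi cell argument [D].

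## 2. Preliminaries

Subcriticality with parameter $\delta$ is equivalent to
$$H_N(v)\ge\tfrac{\delta}{2+\delta}H_N(|v|)\quad\text{for all }N.$$
Every larger potential is subcritical with the same $\delta$. The dilation $v\mapsto\lambda^{-2}v(\cdot/\lambda)$ preserves $\delta$ and multiplies $a$ by $\lambda$.

Fix $\alpha>5$ and a small $\kappa>0$, and let $B_r$ be the ball of radius $r$ about the origin. Let $\mathcal C$ be the class of bounded, compactly supported potentials such that

- **(a)** $\kappa\le a(v)\le1/4$, $\ v\ge-1/\kappa$, and $|v(x)|\le|x|^{-\alpha}$ for $|x|\ge1$;
- **(b)** $H_N(v)\ge\kappa H_N(|v|)$ on $\mathbb R^{3N}$ for all $N$;
- **(c)** either $v\ge\kappa$ on $B_\kappa$, or $v\ge0$ and $v=0$ outside $B_1$.

Constants in $\lesssim$ depend only on $\alpha$, $\kappa$ and the integers $k,p$ below, unless stated otherwise. **They never depend on $\sup v$ or on the range of $v$.**

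### The scattering solution

Condition (b) with $N=2$ gives
$$h:=-2\Delta+v\ge\kappa(-2\Delta+|v|).\tag{2.1}$$
So the functional defining $a$ has a unique minimizer $f=f_v$. It is radial, positive and $C^1$, and $hf=0$. Integrating the radial equation gives
$$f(r)=1-\frac ar+\frac1{2r}\int_r^\infty(t-r)\,t\,v(t)f(t)\,dt.\tag{2.2}$$

**Lemma 2.1.** *For $v\in\mathcal C$ we have $f\lesssim1$, and for $|x|\ge1$,*
$$f\ge\tfrac12,\qquad \big|f-1+a/|x|\big|\lesssim|x|^{2-\alpha},\qquad|\nabla f|\lesssim|x|^{-2}.\tag{2.3}$$
*Moreover, with $m=|v|f$,*
$$\int m(x)(1+|x|^{-1})\,dx\lesssim1,\tag{2.4}$$
$$|\nabla f|^2/f^2\lesssim h\quad\text{as forms}.\tag{2.5}$$

*Proof.* Fix, for the rest of the paper, a smooth $0\le\chi\le1$ that vanishes on $B_1$ and equals $1$ outside $B_2$. The function $h(f-\chi)=2\Delta\chi-v\chi$ is bounded in $L^{6/5}$, so (2.1) bounds $f-\chi$ in $\dot H^1$. Since $-2\Delta f\le f/\kappa$, the mean value inequality gives $f\lesssim1$.

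For $r\ge1$, the last term of (2.2) is at most $\frac1{12}r^{2-\alpha}\sup_{t\ge1}f(t)$ in modulus. This and differentiation of (2.2) give (2.3).

The identity $0<f(0)=1-\int vf/(8\pi|x|)$ bounds $\int v_+f/|x|$. Together with (a) this gives (2.4).

Finally, $\operatorname{div}(\nabla f/f)=v/2-|\nabla f|^2/f^2$. Integration by parts against $|\psi|^2$ gives $|\nabla f|^2/f^2\le-4\Delta+v$, and (2.5) follows from (2.1). ∎

### Counting pairs

**Lemma 2.2.** *Let $u\ge0$ be a potential supported in $B_1$ with $a(u)\ge a_0>0$. There are $c,\ell_0>0$, depending only on $a_0$, such that the Neumann ground state energy of $n$ particles in a cube of side $\ell\ge\ell_0$ is at least $c(n-1)\min(n/\ell^3,1)$. If $u\ge\kappa1_{B_\kappa}$, it is $\gtrsim n(n-1)/\ell^3$ for all $n$.*

*Proof.* The lower bounds in [LY2] involve $u$ only through its range and scattering length. For $n\le c\sqrt\ell$, use the Temple bound [LY2, (3.28), (3.34)] with $\varepsilon=1/2$ and $R=\ell/(8n^{1/3})$. For $c\sqrt\ell\le n\le c\ell^3$, use [LY2, Theorem 3.2], which gives the bound $2\pi a(u)n^2/\ell^3$ whenever $C\ell^{1/6}\le n\le c\ell^3$. For larger $n$, use superadditivity.

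If $n\ge C\ell^3$, every configuration has $\gtrsim n^2/\ell^3$ pairs at distance less than $\kappa$. This gives the last assertion. ∎

For a weight $\omega>0$, define the form
$$\mathcal E_\omega[\psi]=\sum_i\int\omega(x_i)\Big(|\nabla_i\psi|^2+\sum_{j\ne i}u(x_{ij})|\psi|^2\Big).$$
Suppose that $u\ge\kappa1_{B_\kappa}$, that $\ell\ge1$, and that $\omega$ changes by bounded factors over distances of order $\ell$. Apply Lemma 2.2 in a grid of cubes of side a large multiple of $\ell$, and average over translations of the grid. This gives
$$\sum_{i\ne j}\omega(x_i)1(|x_{ij}|\le\ell)\lesssim\ell^3\mathcal E_\omega.\tag{2.6}$$
Taking $\omega=1$ and summing over dyadic $\ell$, we get for $\beta>3$ and $R\ge0$
$$V\big[(1+|x|)^{-\beta}1_{|x|\ge R}\big]\le C_\beta(1+R)^{3-\beta}H_N(\kappa1_{B_\kappa}).\tag{2.7}$$

## 3. Local energy and local particle numbers

In Sections 3–6, $v\in\mathcal C$ vanishes outside $B_R$, where $R\ge3$. We take $\mu>0$ small, independently of $R$, and put $\xi=\mu^{-1/2}$. We work on a torus $\Lambda$ of side $L$, with $L$ large depending on $\mu$ and $R$. The potential is periodized, and $|x|$ is the torus distance. In $\mathcal E_\omega$ we take $u=|v|1_{B_1}$, to which Lemma 2.2 applies by (a) and (c).

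Define
$$G_L(v)=\min_{0\le n\le L^3/8}\inf\operatorname{spec}\big(H_n(v)-\mu n\big),\qquad K_n=H_n(v)-\mu n-G_L(v).$$
Thus $K_n\ge0$ for all $n\le L^3/8$. Let $N$ attain the minimum, and let $\Psi$ be the normalized ground state, so that $K_N\Psi=0$. It is positive, $C^1$, symmetric and translation invariant. We write $\mathbb P$ and $\mathbb E$ for probability and expectation under $\Psi^2$. For real Lipschitz $\theta$,
$$\langle\theta\Psi,K_N\theta\Psi\rangle=\mathbb E|\nabla\theta|^2.\tag{3.1}$$
Set
$$\omega_r(x)=(1+|x|/r)^{-4},\qquad\mathcal N_r(z)=\sum_i\omega_r(x_i-z),\qquad W_i=\sum_{j\ne i}v_-(x_{ij}).$$
We often use the inequality $\omega_r(x)\omega_r(y)\le\omega_r(x+y)$.

**Lemma 3.1.** *There is a constant $r_*\geq1$ such that for $r_*\le r\le\xi$, $z\in\Lambda$ and $\omega=\omega_r(\cdot-z)$,*
$$\mathcal E_\omega+\sum_i\omega(x_i)W_i\lesssim K_n+r^{-2}\mathcal N_r(z)$$
*as forms on $H^1(\Lambda^n)$, for all $n\le L^3/8$.*

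*Proof.* We first show that
$$\sum_{i\ne j}\omega(x_i)v_-(x_{ij})\min(1+|x_{ij}|,r)\lesssim\mathcal E_\omega+r^{-2}\mathcal N_r(z).\tag{3.2}$$
This is trivial if $v\ge0$, so we may use (2.6). Pairs with $|x_{ij}|\le r$ contribute $\lesssim\sum_\ell\ell^{4-\alpha}\mathcal E_\omega$, where the sum is over dyadic $\ell\ge1$.

For the other pairs use $\omega(x_i)\le\sqrt{\omega(x_i)\omega(x_j)}\,(1+|x_{ij}|/r)^2$. Tile $\Lambda$ by cubes $b$ of side comparable to $r$, with occupation numbers $n_b$ and weights $\omega_b$. Since $\alpha-2>3$, the Schur test and (2.6) bound the contribution by a constant times
$$r^{1-\alpha}\sum_{b,b'}\Big(1+\frac{\operatorname{dist}(b,b')}r\Big)^{2-\alpha}\sqrt{\omega_b\omega_{b'}}\,n_bn_{b'}\lesssim r^{1-\alpha}\sum_b\omega_bn_b^2\lesssim r^{1-\alpha}\big(r^3\mathcal E_\omega+\mathcal N_r(z)\big).$$
This proves (3.2).

Next choose a random ball $D$. Draw $\varrho$ with $\operatorname{Prob}(\varrho>t)=(1+t/r)^{-4}$. If $\varrho\le L/8$, let $D=B(z,\varrho)$. Otherwise let $D$ have radius $L/8$ and a uniformly distributed centre. For all $x$ and all $d\le2r$,
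$$\begin{gathered}\operatorname{Prob}(B(x,1)\subset D)\gtrsim\omega(x),\qquad\operatorname{Prob}(\operatorname{dist}(x,D)\le r)\lesssim\omega(x),\\ \operatorname{Prob}(\operatorname{dist}(x,\partial D)\le d)\lesssim\omega(x)\,d/r.\end{gathered}\tag{3.3}$$

For $0<\varepsilon<1$ put $\theta_i=\frac\pi2\min\big(1,\operatorname{dist}(x_i,D)/(\varepsilon r)\big)$. For $S\subset\{1,\dots,n\}$ put
$$\psi_S=\psi\prod_{i\in S}\cos\theta_i\prod_{i\notin S}\sin\theta_i.\tag{3.4}$$
The IMS formula reads
$$\sum_S\langle\psi_S,K_n\psi_S\rangle=\Big\langle\psi,\Big(K_n+\sum_i|\nabla\theta_i|^2\Big)\psi\Big\rangle.$$
In the term with index $S$, split
$$K_n=K_{S^c}+H_S(v)-\mu|S|+\sum_{i\in S,\,j\notin S}v(x_{ij}).$$
Here $K_{S^c}\ge0$. The particles of $S$ are confined to a ball of radius less than $L/4$, so (b) applies to $H_S(v)$. Summing over $S$, we obtain
$$\begin{aligned}&\kappa\sum_i\int1\big(B(x_i,1)\subset D\big)\Big(|\nabla_i\psi|^2+\tfrac12\sum_{j\ne i}u(x_{ij})|\psi|^2\Big)\\&\qquad\le\Big\langle\psi,\Big(K_n+\sum_i\big(|\nabla\theta_i|^2+\mu\cos^2\theta_i\big)+\sum_{i\ne j}\cos^2\theta_i\sin^2\theta_j\,v_-(x_{ij})\Big)\psi\Big\rangle.\end{aligned}$$

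If $\cos\theta_i\sin\theta_j\ne0$, then $\operatorname{dist}(x_i,D)\le r$ and $\operatorname{dist}(x_i,\partial D)\le\varepsilon r+|x_{ij}|$. By (3.3) this has probability $\lesssim(\varepsilon+r^{-1})\,\omega(x_i)\min(1+|x_{ij}|,r)$. Averaging over $D$, and using (3.2) and $\mu\le r^{-2}$, gives
$$\mathcal E_\omega\lesssim K_n+\varepsilon^{-1}r^{-2}\mathcal N_r(z)+(\varepsilon+r^{-1})\mathcal E_\omega.$$
Choose $\varepsilon$ small and $r_*$ large to absorb the last term. The bound on $\sum_i\omega(x_i)W_i$ then follows from (3.2). ∎

**Lemma 3.2.** *For every $p\in\mathbb N$ there is a constant $A$ such that, for all $z$ and $1\le r\le\xi$,*
$$\mathbb E\,\mathcal N_\xi(z)^p\lesssim\xi^p,\qquad\mathbb P\big(\mathcal N_r(z)>A(r^{1/2}+r^2/\xi)\big)\lesssim\xi^{-p}.$$

*Proof.* Take $z=0$. Apply Lemma 2.2 in cubes of side comparable to $\xi$. For each fixed $M$ and small $\mu$, a cube with $n\ge C_M\xi$ particles has energy at least $M\xi^{-2}n$. Summing with the weights $\omega_\xi$, and renaming constants, gives
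$$\mathcal E_{\omega_\xi}\ge M\xi^{-2}\mathcal N_\xi-C_M\xi^{-1}.$$
For $M$ large, Lemma 3.1 therefore yields $\mathcal E_{\omega_\xi}+\xi^{-2}\mathcal N_\xi\lesssim K_N+\xi^{-1}$. By Hardy's inequality in $B_\xi$,
$$Q:=\sum_iq(x_i)\lesssim K_N+\xi^{-1},\qquad q(x)=\omega_\xi(x)\big(|x|^{-2}+\xi^{-2}\big).$$

Let $S=\sum_ig(x_i)$, where $g\ge0$ is Lipschitz, $|\nabla g|^2\lesssim q$, and $g\lesssim bq$ for a number $b$. By (3.1) with $\theta=e^{tS/2}$,
$$\mathbb E[Qe^{tS}]\lesssim t^2\,\mathbb E[Qe^{tS}]+\xi^{-1}\mathbb Ee^{tS}.$$
For $0\le t\le t_0$, with $t_0$ a small constant, this implies $\frac d{dt}\log\mathbb Ee^{tS}\lesssim b/\xi$. Hence
$$\mathbb Ee^{t_0S}\le e^{Cb/\xi}.\tag{3.5}$$

We may take $g=\omega_r$ and $b=r^2$. This proves the moment bound, and also the tail bound for $r\ge\xi^{1/8}$.

We may also take $g=\log_+\big(\sqrt\xi/\max(1,|x|)\big)$ and $b=\xi$. Let $n_\ell$ be the number of particles in $B_\ell$, where $\ell=\xi^{1/4}$. Then $S\ge\frac14n_\ell\log\xi$, so $\mathbb P(n_\ell\ge j)\lesssim\xi^{-t_0j/4}$. For $r\le\xi^{1/8}$ we have $\mathcal N_r\le n_\ell+16\xi^{-1/2}\mathcal N_\ell$. This gives the tail bound in the remaining range. ∎

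## 4. Pointwise bounds on correlation functions

For $k\le N$ and $y\in\Lambda^k$, put
$$\Phi_k(y)=\sqrt{N!/(N-k)!}\;\Psi(y,\cdot)\in L^2(\Lambda^{N-k}),\qquad\rho_k(y)=\|\Phi_k(y)\|^2.$$
For $k>N$ put $\Phi_k=0$. The Schrödinger equation becomes
$$(-\Delta_y+K_{N-k}+U_k)\Phi_k=k\mu\Phi_k,\tag{4.1}$$
where $U_k$ is the sum of all interactions involving one of the first $k$ particles.

**Proposition 4.1.** *For every $k$ and small $\mu$, we have $\sup\rho_k\lesssim\mu^k$. Moreover,*
$$\Big(-\Delta+\sum_{i<j\le k}v_+(y_i-y_j)\Big)\sqrt{\rho_k}\le C_k\sqrt{\rho_k},\tag{4.2}$$
*where $C_k\lesssim1$, and $C_k=k\mu$ if $v\ge0$.*

*Proof.* For $F\ge0$ on $\Lambda^k$, let $[F]_r$ be the supremum over $z\in\Lambda^k$ of the average of $F$ on $\prod_iB(z_i,r)$. Let $P_s=e^{s\Delta_y}$. Covering by balls gives
$$[F]_{r'}\lesssim[F]_r\ \ (r'\ge r),\qquad\int F\prod_ir^{-3}\omega_r(y_i-z_i)\,dy\lesssim[F]_r,\qquad[P_sF]_r\lesssim[F]_{r+\sqrt s}.$$
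Put $W=\sum_{i\le k}W_i$ and $Y(y)=\langle\Phi_k(y),W\Phi_k(y)\rangle$.

*Step 1: the attraction is small on average.* We claim that
$$[Y]_r\lesssim r^{-2}[\rho_k]_r\qquad(r_*\le r\le\xi).\tag{4.3}$$
By symmetry it suffices to treat $W_1$. Let $I=\{1,k+1,\dots,N\}$ and $\omega=\omega_r(\cdot-z_1)$, and set
$$\Pi=\prod_{i=2}^k\omega_r(x_i-z_i),\qquad\mathcal N'=\sum_{i\in I}\omega(x_i),\qquad\theta^2=\frac{\Pi\,\mathcal N'}{1+\mathcal N'}.$$
Then $|\nabla\theta|\lesssim\theta/r$ and $\mathcal N_r(z_1)\le\mathcal N'+k$. Also $\theta^2\ge\Pi\,\omega(x_i)/2$ for each $i\in I$. Lemma 3.1 applied to $\theta\Psi$, together with (3.1), gives
$$\mathbb E\Big[\Pi\sum_{i\in I}\omega(x_i)^2W_i\Big]\lesssim r^{-2}\,\mathbb E\Big[\Pi\sum_{i\in I}\omega(x_i)\Big].$$
On each side, all $i\in I$ contribute equally. Keeping $i=1$ and multiplying by $N!/(N-k)!$ proves (4.3).

*Step 2: smoothing the attraction.* Fix $p=6k+12$ and the corresponding $A$ from Lemma 3.2. Let $r_0\ge r_*$, $r_0+\sqrt s\le\xi$ and $r=1+\sqrt s$. We claim that
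$$\big[\|P_s(W\Phi_k)\|^2\big]_{r_0}\lesssim\frac{r^{-5/2}+(r\xi)^{-1}}{(r_0+\sqrt s)^2}\,[\rho_k]_{r_0}+\xi^{-2k-4}.\tag{4.4}$$
Fix the positions $X=(x_j)_{j>k}$. By Cauchy–Schwarz, $(P_s(W\Phi_k))^2\le(P_sW)\,P_s(W\Phi_k^2)$. Since $v_-\lesssim\omega_1$,
$$(P_sW)(y,X)\lesssim r^{-3}(1+\nu),\qquad\nu=\nu(y,X)=\max_{i\le k}\sum_{j>k}\omega_r(x_j-y_i).$$
The set of $X$ with $\nu\le16A(r^{1/2}+r^2/\xi)$ contributes $\lesssim(r^{-5/2}+(r\xi)^{-1})P_sY$ to $\|P_s(W\Phi_k)\|^2$. By (4.3), this gives the first term in (4.4).

It suffices to estimate the remaining contribution in $[\,\cdot\,]_1$. Let $y\in\prod_iB(z_i,1)$, and let $y'$ be the integration variable in $P_s(W\Phi_k^2)$. If $\nu>16A(r^{1/2}+r^2/\xi)$, then the configuration $(y',X)$ belongs to
$$\mathcal B=\big\{\mathcal N_r(z_i)>A(r^{1/2}+r^2/\xi)\text{ for some }i\le k\big\}.$$
Let $\Sigma=1+\sum_i\mathcal N_\xi(z_i)$, evaluated at $(y',X)$. Then $1+\nu\lesssim\Sigma$, and
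$$W(y',X)\lesssim\frac{\Sigma}{\prod_i\omega_\xi(y_i'-z_i)},\qquad\int_{\prod_iB(z_i,1)}P_s(y,y')\,dy\lesssim\prod_i\omega_\xi(y_i'-z_i)^2.$$
By the symmetry of $\Psi$ and Lemma 3.2, the contribution is $\lesssim\mathbb E[\Sigma^{k+2}1_{\mathcal B}]\lesssim\xi^{k+2-p/2}$. This proves (4.4).

*Step 3: an averaged bound.* The semigroup $e^{-sK_{N-k}}$ is a positivity preserving contraction that commutes with $P_s$. Also $\Phi_k\ge0$ and $U_k\ge-W$. So Duhamel's formula for (4.1), up to time $t=\varepsilon^2\xi^2$ with $\varepsilon\le1/2$, gives
$$\|\Phi_k(y)\|\lesssim\|P_t\Phi_k(y)\|+\int_0^t\|P_s(W\Phi_k)(y)\|\,ds.$$
By Lemma 3.2, $[\|P_t\Phi_k\|^2]_{r_0}\lesssim[\rho_k]_{\varepsilon\xi}\lesssim\varepsilon^{-3k}\mu^k$. Furthermore,
$$\int_0^t\frac{(1+\sqrt s)^{-5/4}+(\xi\sqrt s)^{-1/2}}{r_0+\sqrt s}\,ds\lesssim r_0^{-1/4}+\varepsilon^{1/2}.$$
Minkowski's inequality and (4.4) yield
$$[\rho_k]_{r_0}^{1/2}\le C\varepsilon^{-3k/2}\mu^{k/2}+C\big(r_0^{-1/4}+\varepsilon^{1/2}\big)[\rho_k]_{r_0}^{1/2}.$$
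Fix $r_0$ large and $\varepsilon$ small. Then $[\rho_k]_{r_0}\lesssim\mu^k$.

*Step 4: the pointwise bound.* Since $|\nabla\sqrt{\rho_k}|\le\|\nabla\Phi_k\|$, equation (4.1) implies
$$\sqrt{\rho_k}\,\Delta\sqrt{\rho_k}\ge\langle\Phi_k,(K_{N-k}+U_k-k\mu)\Phi_k\rangle.$$
This proves (4.2) if $v\ge0$.

Otherwise let $\mathcal N$ be $\mathcal N_{r_*}(y_i)$, counted over the last $N-k$ particles. Cauchy–Schwarz over unit cubes, (2.6) and Lemma 3.1 give $\mathcal N^2\lesssim K_{N-k}+\mathcal N$. Thus $\mathcal N\le\varepsilon'K_{N-k}+C_{\varepsilon'}$ for every $\varepsilon'>0$. Since $W_i\lesssim1+\mathcal N$, we get $W\le K_{N-k}+C$ for each fixed $y$, and (4.2) follows.

The mean value inequality for (4.2), together with Step 3, gives $\sup\rho_k\lesssim\mu^k$. ∎

We also need $\rho_k$ to be small inside a strong core. Call a family of potentials in $\mathcal C$ **regular** if one of the following holds:

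1. All its members are nonnegative.
2. Its members are uniformly bounded.
3. For some $r_1\in(0,1)$, its members are at least $M_*$ on $B_{r_1}$ and uniformly bounded outside $B_{r_1}$.

Here $M_*=M_*(\alpha,\kappa)$ is a large constant fixed in the next proof. From now on, constants may also depend on $r_1$ and on these uniform bounds.

**Lemma 4.2.** *In a regular family, $\rho_k(y)\lesssim\mu^kf(y_i-y_j)^2$ for $2\le k\le4$ and $i\ne j$.*

*Proof.* In case 2, Harnack's inequality and (2.3) give $f\gtrsim1$, and we are done.

Put $b=1$ in case 1, and $b=r_1+\tau$ with a small $\tau>0$ in case 3. For the same reasons, $f\gtrsim1$ on $|x|\ge b$. Let $C'=\max_{k\le4}C_k$, let $g(r)=rf(r)$, and define
$$F(r)=f(r)\Big(1-\frac{C'}2\int_0^r\frac1{g(t)^2}\int_0^tg(t')^2\,dt'\,dt\Big).$$
Then $hF=C'f\ge C'F$. We claim that $F\ge f/2$ on $B_b$.

In case 1, this holds because $g$ is increasing and $C'=4\mu$. In case 3, the equation $g''=vg/2$ gives $g'/g\ge\sqrt{M_*/2}$ on $(0,r_1]$. Since $(g'/g)'=v/2-(g'/g)^2$ and $v\geq-1/\kappa$, the function $g$ remains increasing up to $r_1+\tau$ if $\tau$ is small in terms of $\kappa$. Hence $g(t)^{-2}\int_0^tg^2\le M_*^{-1/2}+\tau$ for $t\le b$. The claim follows on choosing $M_*$ large and $\tau$ small in terms of $C'$.

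On $\{|y_i-y_j|<b\}\subset\Lambda^k$, the function $\sqrt{\rho_k}$ is a subsolution for $-\Delta+v(y_i-y_j)-C'$, and $F(y_i-y_j)$ is a positive supersolution. Their ratio therefore attains its maximum on the boundary, where it is $\lesssim\mu^{k/2}$. ∎

## 5. The pair density

By translation invariance, $\rho_2$ is a function of the relative coordinate $x$. The quantity
$$\sigma=\operatorname{div}\big(f^2\nabla(\rho_2/f^2)\big)$$
measures its deviation from a multiple of $f^2$.

**Proposition 5.1.** *For a regular family there is $\gamma\in(0,1/2)$ such that*
$$\int_{|x|\le R}(1+|x|)^{2-\alpha}f^{-2\gamma}|\sigma|\,dx\lesssim\mu^3.$$

*Proof.* We may assume $N\ge2$. In this proof $x\in\mathbb R^3$, $v$ is the potential on $\mathbb R^3$, and a subscript $L$ denotes periodization. Put
$$\Phi(x)=\Phi_2(x/2,-x/2),\qquad U(x)=\sum_{j\ge3}\sum_\pm v_L(\pm x/2-x_j),$$
$$\mathcal A=K_{N-2}-\tfrac12\Big(\sum_{j\ge3}\nabla_j\Big)^2+\mu\ \ge\ \mu.$$
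Since $\Psi$ has total momentum zero, (4.1) becomes
$$(h+\mathcal A)\Phi=J,\qquad J=J_0-(v_L-v)\Phi,\qquad J_0=(3\mu-U)\Phi.\tag{5.1}$$
On $B_R$ we have $J=J_0$. With $\varphi=\Phi/f$, equation (5.1) reads
$$-2\operatorname{div}(f^2\nabla\varphi)+f^2\mathcal A\varphi=fJ.\tag{5.2}$$
As $\rho_2/f^2=\|\varphi\|^2$, it follows that
$$\sigma=\mathfrak e-\langle\Phi,J\rangle,\qquad\mathfrak e:=2f^2\|\nabla\varphi\|^2+f^2\|\mathcal A^{1/2}\varphi\|^2.\tag{5.3}$$

*Step 1: the source.* Write $\Phi_3(x;y)=\Phi_3(x/2,-x/2,y)$. Then
$$\langle\Phi(x'),U(x)\Phi(x)\rangle=\sum_\pm\int_\Lambda v_L(\pm x/2-y)\,\langle\Phi_3(x';y),\Phi_3(x;y)\rangle\,dy.$$
Lemma 4.2 gives $\|\Phi_3(x';y)\|\lesssim\mu^{3/2}f(x')$ and $|v_L(\pm x/2-y)|\,\|\Phi_3(x;y)\|\lesssim\mu^{3/2}m_L(\pm x/2-y)$. Using (2.4), and Lemma 4.2 for the term $3\mu\Phi$, we get
$$|\langle\varphi(x'),J(x)\rangle|\lesssim\mu^3\qquad(x,x'\in B_R).\tag{5.4}$$
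In particular $|\langle\Phi,J\rangle|\lesssim\mu^3f$. Since $\alpha-2>3$, only $\mathfrak e$ remains to be estimated.

Let $\bar U$ be $U$ with $|v|$ in place of $v$. Expand $\langle\bar U\Phi(x),\bar U\Phi(x')\rangle$ as a double sum over particles $j,j'\ge3$. Use Lemma 4.2 with $k=3$ when $j=j'$, and with $k=4$ when $j\ne j'$. This gives
$$\langle\bar U\Phi(x),\bar U\Phi(x')\rangle\lesssim\mu^4+\mu^3\sum_\pm(m*m)_L\Big(\frac{x\pm x'}2\Big).$$
Because $m$ is radial, (2.4) implies $|\hat m(p)|\lesssim\min(1,|p|^{-1})$. Let $g_s$ be the kernel of $e^{2s\Delta}$ on $\mathbb R^3$. Expanding $(m*m)_L$ in a Fourier series, and taking $L^{-3}\le\mu$, we obtain
$$\big\|(g_s*|J_0|)(x)\big\|^2\lesssim\mu^4+\frac{\mu^3}{L^3}\sum_{p\in(2\pi/L)\mathbb Z^3}|\hat m(p)|^2e^{-s|p|^2/2}\lesssim\mu^4+\mu^3\min(s^{-1/2},s^{-3/2}).\tag{5.5}$$

*Step 2: the free solution.* Define
$$\Phi^0=(-2\Delta+\mathcal A)^{-1}J=\int_0^\infty e^{-s\mathcal A}\,g_s*J\,ds.$$
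We have $|\nabla g_s|\lesssim s^{-1/2}g_{2s}$ and $\|\mathcal A^{1/2}e^{-s\mathcal A}\|\lesssim s^{-1/2}e^{-\mu s/2}$.

The term $(v_L-v)\Phi$ has norm $\lesssim\mu\sum_{n\in\mathbb Z^3\setminus0}m(x-nL)$. So its contributions to $\nabla\Phi^0$ and $\mathcal A^{1/2}\Phi^0$ on $B_R$ tend to zero as $L\to\infty$, uniformly in $v$. By (5.5), for large $L$ and $|x|\le R$,
$$\|\nabla\Phi^0\|+\|\mathcal A^{1/2}\Phi^0\|\lesssim\int_0^\infty\frac{e^{-\mu s/2}}{\sqrt s}\Big(\mu^2+\mu^{3/2}\min(s^{-1/4},s^{-3/4})\Big)ds\lesssim\mu^{3/2}.\tag{5.6}$$

*Step 3: adding the pair interaction.* Let $\phi=\Phi^0(0)$ and $\Gamma=(\mathcal A/2)^{1/2}$, and define
$$\Theta(x)=\Phi^0(x)-\phi+\frac a{|x|}\big(1-e^{-|x|\Gamma}\big)\phi,\qquad Z=\Phi-f\phi-\chi\Theta.$$
By (5.6), $\|\mathcal A^{1/2}\phi\|\lesssim\mu^{3/2}$. For $1\le|x|\le R$ we also get
$$|x|^{-1}\|\Theta\|+\|\nabla\Theta\|+\|\mathcal A^{1/2}\Theta\|\lesssim\mu^{3/2}.\tag{5.7}$$
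Since $\Phi$ is bounded, $\Phi-\Phi^0=-(-2\Delta+\mathcal A)^{-1}(v\Phi)$. The decomposition
$$Z=(\Phi-\Phi^0)+(1-\chi)(\Phi^0-\phi)+\Big(1-f-\frac{a\chi}{|x|}\Big)\phi+\frac{a\chi}{|x|}e^{-|x|\Gamma}\phi$$
then shows that $Z$ lies in the form domain of $-2\Delta+\mathcal A$ on $\mathbb R^3$. The two middle terms have compact support, and the last decays exponentially.

Away from the origin, $(-2\Delta+\mathcal A)\Theta=J-(1-a/|x|)\mathcal A\phi$. Hence, in the weak sense,
$$\begin{aligned}(h+\mathcal A)Z={}&(1-\chi)(-2\Delta+\mathcal A)\Phi^0-\big(f-\chi(1-a/|x|)\big)\mathcal A\phi\\&-v\chi\Theta+4\nabla\chi\cdot\nabla\Theta+2(\Delta\chi)\Theta.\end{aligned}$$
Pair this equation with $Z$, and put
$$E=\int_{\mathbb R^3}\big(\|\nabla Z\|^2+\|\mathcal A^{1/2}Z\|^2+|x|^{-2}\|Z\|^2\big).$$
By (2.1) and Hardy's inequality, the left side is $\gtrsim E$. Each term on the right is $\lesssim\mu^{3/2}E^{1/2}$:

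- For the first, integrate by parts and use (5.6).
- For the second, $f-\chi(1-a/|x|)$ is bounded in $L^2$ by (2.3).
- For the others, use (5.7) and the fact that $|x|^2v\chi$ is bounded in $L^2$.

So $E\lesssim\mu^3$. Since $\varphi=\phi+(\chi\Theta+Z)/f$, the bounds (2.3) and (5.7) give
$$\int_{1\le|x|\le R}|x|^{2-\alpha}\,\mathfrak e\,dx\lesssim\mu^3.\tag{5.8}$$

*Step 4: inside the core.* Let $\bar\varphi$ be the average of $\varphi$ on $B_2\setminus B_1$. By (5.8) and Poincaré's inequality,
$$\|\mathcal A^{1/2}\bar\varphi\|^2+\int_{B_2\setminus B_1}\|\varphi-\bar\varphi\|^2\lesssim\mu^3.$$
For $0<\gamma<1/2$, put
$$\eta=(1-\chi)f^{-\gamma},\qquad I=\int\eta^2\mathfrak e,\qquad I'=\int\eta^2|\nabla f|^2\|\varphi-\bar\varphi\|^2.$$
These integrals are finite because $f$ is positive and $C^1$. With constants independent of $\gamma$,
$$\int f^2|\nabla\eta|^2\|\varphi-\bar\varphi\|^2\lesssim\mu^3+\gamma^2I'.$$
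Test (5.2) with $\eta^2(\varphi-\bar\varphi)$. The right side is $O(\mu^3)$ by (5.4), so Cauchy–Schwarz gives
$$I\lesssim\mu^3+\gamma^2I'.$$
Next apply (2.5) to $\eta f(\varphi-\bar\varphi)$, and use $\langle f\psi,hf\psi\rangle=2\int f^2|\nabla\psi|^2$. This gives
$$I'\lesssim\int f^2\big\|\nabla\big(\eta(\varphi-\bar\varphi)\big)\big\|^2\lesssim I+\mu^3+\gamma^2I'.$$
For a small fixed $\gamma$, the last two inequalities imply $I\lesssim\mu^3$. Together with (5.3), (5.4) and (5.8), this proves the proposition. ∎

## 6. Deforming the potential

Write $\|d\|_*=\sup_x(1+|x|)^{\alpha-2}|d(x)|$.

**Proposition 6.1.** *Let $(v_s)_{0\le s\le1}$ be an $L^1$-continuous path in a regular family. Suppose that all $v_s$ vanish outside $B_R$ and have the same scattering length, and that their scattering solutions satisfy*
$$\|f_s-f_{s'}\|_*\le B|s-s'|,\qquad\inf f_s\ge s/B.$$
*Then $|G_L(v_0)-G_L(v_1)|\le C\mu^3L^3$, where $C$ depends only on $B$ and the constants of the family.*

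*Proof.* Let $v,w$ be two potentials on the path. Put $f=f_v$ and $d=f_w-f_v$. Since the scattering lengths agree, $d$ vanishes outside $B_R$. The two scattering equations give
$$(w-v)f=2f^{-1}\operatorname{div}\big(f^2\nabla(d/f)\big)-(w-v)d.$$
Use the ground state for $v$ as a trial state for $w$, and integrate by parts twice:
$$\frac{G_L(w)-G_L(v)}{L^3}\le\frac12\int(w-v)\rho_2=\int\frac df\,\sigma-\frac12\int(w-v)\,d\,\frac{\rho_2}f.$$
By Proposition 5.1 and Lemma 4.2, the right side is
$$\lesssim\|d\|_*\Big(\mu^3(\inf f)^{2\gamma-1}+\mu^2\|w-v\|_1\Big).$$
Apply this in both directions to consecutive points of the partition $s=j/n$, sum over $j$, and let $n\to\infty$. The terms containing $\|w-v\|_1$ vanish in the limit by uniform continuity. So does the term at $s=0$, because $\inf f_0>0$. What remains is $\lesssim\mu^3\int_0^1s^{2\gamma-1}ds\lesssim\mu^3$. ∎

Our main path interpolates the scattering solutions linearly. Given $v_0,v_1\in\mathcal C$ with equal scattering lengths, define
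$$f_s=(1-s)f_0+sf_1,\qquad v_s=\frac{(1-s)v_0f_0+sv_1f_1}{f_s}.\tag{6.1}$$
Then $2\Delta f_s=v_sf_s$, the path is $L^1$-continuous, and $v_s(x)$ lies between $v_0(x)$ and $v_1(x)$. We have $\|f_1-f_0\|_*\lesssim1$ by (2.3). By Harnack's inequality, $\inf f_1$ is bounded below in terms of $\sup|v_1|$.

If $\min(v_0,v_1)$ is subcritical, then so is every $v_s$, and its scattering length equals that of the endpoints. Proposition 6.1 thus applies whenever this path lies in a regular family, with $B$ independent of $\sup v_0$.

## 7. Proofs of the theorems

### Truncating the tail and the core

**Lemma 7.1.** *Let $v$ be subcritical, with a repulsive core, and $O(|x|^{-\beta})$ at infinity for some $\beta>3$. Put $v^R=v1_{B_R}$. For large $R$, the potential $v^R$ is subcritical with a parameter independent of $R$. Moreover $a(v^R)\to a(v)$, and*
$$|e_{v^R}(\rho)-e_v(\rho)|\le CR^{3-\beta}e_v(\rho).$$

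*Proof.* For suitable $\kappa$ and $c$ we have $H_N(v)\ge cH_N(|v|)\ge cH_N(\kappa1_{B_\kappa})$. So (2.7) gives $\pm V[v-v^R]\le CR^{3-\beta}H_N(v)$, which proves the energy bound.

The same inequality holds for the subcritical potential $v-\frac\delta2v_-$. It shows that $H_N(v^R-\frac\delta2v^R_-)\ge0$ for large $R$.

Finally, $\int|v-v^R||\varphi|^2\le o(1)(1+\|\nabla\varphi\|_2^2)$ for $\varphi-1\in\dot H^1$, and the functional defining $a$ is coercive as in (2.1). Hence $a(v^R)\to a(v)$. ∎

**Lemma 7.2.** *Under the same assumptions, $\min(v,M)$ is subcritical for large $M$.*

*Proof.* Only (C2) and (C3) need proof. Let $X=T+V[\min(v_+,M)]$, and let $t_i$ be the distance from $x_i$ to its nearest neighbour. Take $b<b'$ with $v\le M$ on $|x|>b$. Let $\theta$ be Lipschitz, equal to $\pi/2$ on $[0,b]$ and to $0$ on $[b',\infty)$.

Use the partition (3.4) with $\theta_i=\theta(t_i)$. Where $\psi_S\ne0$, all distances within $S$ exceed $b$. Apply the subcriticality of $v$ to the particles of $S$, and sum over $S$. Since $|\nabla t_i|^2=2$,
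$$(1+\delta)V[v_-]\le X+2\sum_i\theta'(t_i)^2+(1+\delta)\sum_i1(t_i<b')W_i.\tag{7.1}$$
It suffices to make the last two terms an arbitrarily small multiple of $X$.

Fix $\varepsilon>0$. By (2.7) there is $R'$ such that the pairs with $|x_{ij}|>R'$ contribute at most $\varepsilon X$ to $\sum_iW_i$. The rest of $W_i$ is at most $Cn_i$, where $n_i$ counts the other particles within distance $R'$ of $x_i$.

Suppose that $v\ge D$ on $B_d$ and $M\ge D$. A cube of side $R'$ holding $n\ge C_{R'}d^{-3}$ particles contains at least $c_{R'}d^3n^2$ pairs at distance less than $d$. Consequently, for some $n_0=n_0(R',d)$,
$$\sum_in_i1(n_i>n_0)\le C_{R'}(Dd^3)^{-1}X.$$
Under (C2) or (C3), $Dd^3$ can be made arbitrarily large. Fix $D$ and $d$ accordingly. It remains to make
$$\sum_i\big(\theta'(t_i)^2+n_01(t_i<b')\big)\tag{7.2}$$
an arbitrarily small multiple of $X$.

Under (C3), take $b$ small, $b'=2b$, $|\theta'|\le2/b$ and $M\ge\max(b^{-3},\sup_{|x|>b}v)$. Then $\min(v,M)\ge(2b)^{-3}$ on $B_{2b}$. So (7.2) is at most $C(b+n_0b^3)X$.

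Under (C2), take $b=r_c+M^{-1/2}$ and $b'=r_c+M^{-1/4}$, with $\theta$ affine in $\log(t-r_c)$ on $[b,b']$. For every $\varrho\le2r_c$,
$$\int_0^\varrho\frac{|g|^2\,t^2\,dt}{\big((t-r_c)_++M^{-1/2}\big)^2}\le C\int_0^\varrho\big(|g'|^2+M1_{t<r_c}|g|^2\big)t^2\,dt.$$
This is trivial for $\varrho\le r_c$. For $\varrho>r_c$, it follows from the one-dimensional Hardy inequality with boundary term $\sqrt M|g(r_c)|^2$, and from the trace inequality on $[r_c-M^{-1/2},r_c]$.

Apply this inequality in the variable $x_i$, along rays in the Voronoi cells of the other particles, and sum over $i$. It shows that (7.2) is at most $C\big((\log M)^{-2}+n_0M^{-1/2}\big)X$. ∎

### A chain of deformations

Write $v\sim w$ if $|G_L(v)-G_L(w)|\le C\mu^3L^3$ for $\mu\le\mu_0$ and all sufficiently large $L$. Below, $C$ and $\mu_0$ depend on the given potential but not on the truncation radius $R$.

For $0<a\le1/4$, let $u_a=t1_{B_1}$ be the square barrier with scattering length $a$. We will use monotone convergence of forms: for $v$ of finite range, $G_L(\min(v,M'))\to G_L(v)$ at fixed $L$, and $a(\min(v,M'))\to a(v)$, as $M'\to\infty$.

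**Case (A).** Let $v\ge0$ be supported in $B_1$ with $a\le1/4$, which can be arranged by dilation. Join $\min(v,M')$ by (6.1) to the square barrier of the same scattering length. For large $M'$ these paths lie in one regular family of the first kind. Apply Proposition 6.1 and let $M'\to\infty$. This gives $v\sim u_a$.

In particular, hard spheres are equivalent to $u_a$, uniformly for $a$ in compact subsets of $(0,1/4]$. So $v$ is equivalent to hard spheres.

**Case (B).** Dilate so that $a\le1/8$, $v$ is bounded outside $B_{1/2}$, and $|v|\le|x|^{-\alpha}$ for $|x|\ge1$. Let $R$ be large and put $a_R=a(v^R)$. We prove that $v^R\sim u_{a_R}$ in three steps.

*Step 1: replacing a singular core.* Under (C1), put $w=v^R$ and go to Step 2.

Otherwise, Lemmas 7.2 and 7.1 provide $M_0$ such that $\min(v,M_0)^R$ is subcritical, uniformly for large $R$. Fix $\kappa$ using this parameter, the core, $\inf v$ and $a$. Then fix $M\ge\max(M_0,M_*)$. For large $M'\ge M$, put
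$$v_0=\min(v,M')^R,\qquad w_t=\min(v,M)^R+t1_{B_1}\quad(t\ge0).$$
The function $t\mapsto a(w_t)$ is continuous and strictly increasing, and $a(w_0)\le a(v_0)\le1/4$.

If $\kappa\le a(w_t)\le1/4$, then (2.3) bounds the logarithmic derivative of $rf_{w_t}(r)$ at $r=1$. For $t>1/\kappa$, this derivative is at least $\sqrt{(t-1/\kappa)/2}$. Hence there is $t=t(M',R)$, bounded independently of $M'$ and $R$, with $a(w_t)=a(v_0)$.

Join $v_0$ to this $w_t$ by (6.1). Every potential on the path is at least $\min(v,M)^R$, so the paths lie in $\mathcal C$. Choose $r_1$ such that $v\ge M$ on $B_{r_1}$ and $v$ is bounded outside $B_{r_1}$. Then the paths form one regular family of the third kind.

Apply Proposition 6.1 and let $M'\to\infty$; the parameter $t$ converges monotonically. We obtain $v^R\sim w$, where $a(w)=a_R$ and $w\in\mathcal C$ satisfies (C1) and is bounded uniformly in $R$.

*Step 2: removing the attraction.* Let $F_s$ and $a_s$ be the scattering solution and scattering length of $w+sw_-$, for $0\le s\le1$. Put
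$$\lambda_s=a_R/a_s\in[c,1],\qquad v_s=\lambda_s^{-2}(w+sw_-)(\cdot/\lambda_s).$$
This path is $L^1$-continuous and has constant scattering length $a_R$. After decreasing $\kappa$, it lies in a regular family of the second kind, so $\inf f_s\gtrsim1$.

Differentiating the scattering problem gives
$$(-2\Delta+w+sw_-)\partial_sF_s=-w_-F_s,\qquad8\pi\,\partial_sa_s=\int w_-F_s^2.$$
By (2.1) and local elliptic estimates, $F_s$, $\nabla F_s$, $\partial_sF_s$ and $\partial_sa_s$ are uniformly bounded. By (2.2), the remainder $E_s=F_s-1+a_s/r$ therefore satisfies $|\partial_sE_s|+r|\partial_rE_s|\lesssim r^{2-\alpha}$ for $r\ge1$. Since
$$f_s(r)=F_s(r/\lambda_s)=1-a_R/r+E_s(r/\lambda_s),$$
the map $s\mapsto f_s$ is Lipschitz in $\|\cdot\|_*$. Proposition 6.1 gives $w\sim\tilde w$, where $\tilde w=\lambda_1^{-2}w_+(\cdot/\lambda_1)$.

*Step 3: reaching the square barrier.* Both $\tilde w$ and $u_{a_R}$ are nonnegative, uniformly bounded, and uniformly positive near the origin. The path (6.1) gives $\tilde w\sim u_{a_R}$.

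Thus $v^R$ is equivalent to hard spheres of scattering length $a_R$, with constants independent of $R$.

### Proof of Theorem 1

Let $w$ be one of the finite-range potentials at the ends of these chains: $v$ in case (A), $v^R$ in case (B), or hard spheres. Let $R$ bound its range, and let $E^{\rm D}(n,\ell)$ be its Dirichlet ground state energy in a cube of side $\ell$.

By the standard theory of the thermodynamic limit [R, §3.5], $E^{\rm D}(n,\ell)/\ell^3\to e_w(\rho)$ whenever $\ell\to\infty$ and $n/\ell^3\to\rho\in[0,1/8]$. The limit is convex and continuous, with $e_w(0)=0$. Here it is also nonnegative. Put
$$p_w(\mu)=\max_{0\le\rho\le1/8}\big(\mu\rho-e_w(\rho)\big).$$

We check that $G_L(w)/L^3\to-p_w(\mu)$. With $D(\ell)=\min_{n\le L^3/8}(E^{\rm D}(n,\ell)-\mu n)$, it suffices to show
$$D(L)-CL^{5/2}\le G_L(w)\le D(L-R).$$
The upper bound is immediate. For the lower bound we may assume $w\in\mathcal C$, by monotone convergence. Lemma 3.1, applied to $\Psi$ and integrated over $z$, gives $\mathbb E\sum_iW_i\lesssim L^3$.

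Now use (3.4) with angles equal to $\pi/2$ within distance $\sqrt L$ of the three coordinate planes through a uniformly random point, and equal to $0$ beyond distance $2\sqrt L$. The particles of $S$ lie in a Dirichlet cube and contribute at least $D(L)$. On average, the localization error and the terms involving the other particles cost $\lesssim L^{-1/2}(N+\mathbb E\sum_iW_i)\lesssim L^{5/2}$. This proves the lower bound.

Now let $w$ be $v$ in case (A), or $v^R$ in case (B). Let $e^{\rm hs}$ and $p^{\rm hs}$ refer to hard spheres of scattering length $a(w)$. The chains give
$$|p_w(\mu)-p^{\rm hs}(\mu)|\le C\mu^3\qquad(0<\mu\le\mu_0).\tag{7.3}$$
By [D, LY1], $e^{\rm hs}(\rho)$ is comparable to $\rho^2$ for small $\rho$. After decreasing $\mu_0$, it follows that $p_w(\mu)\ge c\mu^2$ for $\mu\le\mu_0$.

Let $\mu$ be a subgradient of $e^{\rm hs}$ at a small $\rho$. Then $0<\mu\le e^{\rm hs}(2\rho)/\rho\le C\rho$, and (7.3) gives
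$$e_w(\rho)\ge\mu\rho-p_w(\mu)\ge e^{\rm hs}(\rho)-C\rho^3.$$

Conversely, let $\mu$ be a subgradient of $e_w$ at $\rho$. It is positive by the bound just proved. Put $\mu'=\min(\mu,\mu_0)$. Since $p_w$ is convex and $p_w(0)=0$,
$$c\mu'\le p_w(\mu')/\mu'\le p_w(\mu)/\mu\le\rho.$$
For small $\rho$ this forces $\mu=\mu'\le C\rho$. Hence
$$e_w(\rho)=\mu\rho-p_w(\mu)\le e^{\rm hs}(\rho)+C\rho^3.$$

This proves case (A). In case (B), $C$ and the range of $\rho$ are independent of $R$. Let $R\to\infty$, using Lemma 7.1 and the continuity in $a$ of $e_a^{\rm hs}(\rho)=a^{-5}e_1^{\rm hs}(\rho a^3)$. ∎

### Proof of Theorem 3

By Lemma 7.1, for large $R$ the potential $v^R$ satisfies (B) and has positive scattering length. Theorem 1 and [D, LY1] give $e_{v^R}(\rho)/\rho^2\to4\pi a(v^R)$ as $\rho\to0$. Now let $R\to\infty$ in Lemma 7.1. ∎
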